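\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A Sharp Container Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sharp form of the basic, one-step hypergraph container lemma. If an $s$-uniform hypergraph $\HH$ on $n$ vertices satisfies $\Delta_t(\HH)\le Ktq^{t-1}e(\HH)/n$ for all $t$, then its independent sets have fingerprints of size at most $30qn+2s$ and containers of size at most $(1-1/K)n$. The container size is exactly optimal. The fingerprint size improves to the asymptotically optimal $(1+o(1))qn$ when $K/s$ and $qn/s$ tend to infinity. This removes all the polynomial losses in $s$ from the efficient container lemma of Balogh and Samotij, and it avoids the logarithmic loss inherent in the Park--Pham theorem. The main ingredient is a second-moment estimate in which pivotal vertices force edges to overlap almost completely.
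\end{abstract}

\section{Introduction}

The container method of Balogh, Morris, and Samotij~\cite{BMS} and Saxton and Thomason~\cite{ST} rests on one basic lemma. If the edges of a hypergraph are well spread out, then each independent set has a small subset, its fingerprint, from which one can read off many vertices that the independent set avoids. The strength of the lemma is measured by the size of the fingerprint and the number of excluded vertices. In this paper we optimise both at once.

Let $\HH$ be a hypergraph with $e(\HH)$ edges on a set $V$ of $n$ vertices. We write $\II(\HH)$ for its family of independent sets, $\deg_\HH T$ for the number of edges containing a set $T$, and $\Delta_t(\HH)$ for the largest degree of a $t$-element set. A \emph{container scheme} for $\HH$ consists of a family $\cS\subseteq 2^V$ and maps $g\colon\II(\HH)\to\cS$ and $f\colon\cS\to2^V$ such that, for all $I,I'\in\II(\HH)$,
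\begin{itemize}
\item[(a)] $g(I)\subseteq I\subseteq f(g(I))$;
\item[(b)] if $g(I)\subseteq I'$ and $g(I')\subseteq I$, then $g(I)=g(I')$.
\end{itemize}
The sets $S\in\cS$ are the \emph{fingerprints} and the sets $f(S)$ are the \emph{containers}.

The lemmas in~\cite{BMS,ST} lose factors that are superexponential in the uniformity $s$. Balogh and Samotij~\cite{BS} made these losses polynomial. Campos and Samotij~\cite{CS} lowered the degree of the polynomial, and Campos and Cheng~\cite{CC} recently obtained polylogarithmic bounds by combining~\cite{CS} with the method of Park and Pham~\cite{PP}. For an $s$-uniform hypergraph with $\Delta_t(\HH)\le Kq^{t-1}e(\HH)/n$ for all $t$, these results give the following bounds. Note that the case $t=1$ of this hypothesis forces $K\ge s$.

\begin{center}
\begin{tabular}{lll}
 & fingerprint size & excluded vertices\\ \hline
\cite[Theorem~1.1]{BS}, if $qn\ge100sK$ & $10^6s^5\cdot qn$ & $n/(10^3s^4K)$\\
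\cite[Theorem~C]{CS} & $32Ks^2\cdot qn$ & $n/(2K)$\\
\cite[Theorem~1.1]{CC}, with $\delta=1/(2K)$ & $O(K\log s\log n)\cdot qn$ & $n/(2K)$
\end{tabular}
\end{center}

Campos and Cheng also conjectured a large-deviation form of the Park--Pham theorem, which would apply to random sets of density $O(q\log s)$. Ortega~\cite{Ort} proved it up to a factor of $\log n$, and he reports that Han and Zhan have announced a full proof. The factor $\log s$ cannot be removed from such estimates, even under the hypothesis above. Indeed, the complete $s$-partite $s$-uniform hypergraph with parts of size $1/q$ satisfies the hypothesis with $K=s$. When $q$ is small, a random set needs density of order $q\log s$ to contain one of its edges.

Our main result shows that the container lemma does not have to pay this logarithm. It also needs no factor of $K$ in the fingerprint size and loses nothing in the number of excluded vertices.

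\begin{thm}\label{thm:simple}
Let $\HH$ be a nonempty $s$-uniform hypergraph with $n$ vertices, and let $q\in(0,1)$ and $K>0$ satisfy
\begin{equation}\label{eq:deg}
\Delta_t(\HH)\le K\cdot t\,q^{t-1}\cdot\frac{e(\HH)}{n}\qquad\text{for all }t\in\{1,\dots,s\}.
\end{equation}
Then $\HH$ has a container scheme in which every fingerprint $S$ satisfies
\[
|S|\le 30qn+2s\qquad\text{and}\qquad |f(S)|\le\Bigl(1-\frac1K\Bigr)n.
\]
Moreover, for every $\eps>0$ there is a $C$, depending only on $\eps$, such that the first bound may be replaced by $|S|\le(1+\eps)qn$ whenever $K\ge Cs$ and $qn\ge Cs$.
\end{thm}

The factor $t$ in~\eqref{eq:deg} only weakens the hypothesis. We include it because it is the normalisation under which the constant $1+\eps$ is sharp. The stronger, $\ell^2$ form of the lemma of Balogh and Samotij improves in the same way; see Theorem~\ref{thm:l2}.

\subsection{Lower bounds}

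The container size in Theorem~\ref{thm:simple} cannot be reduced. Fix $q$ and a rational $K\ge s$, and let $\HH$ consist of all $s$-sets that meet a given set $A$ of $n/K$ vertices in exactly one vertex. Then $\Delta_1(\HH)=Ke(\HH)/n$ and $\Delta_t(\HH)=O(e(\HH)/n^t)$, so~\eqref{eq:deg} holds for large $n$. The complement of $A$ is an independent set with $(1-1/K)n$ vertices.

The fingerprint size cannot be reduced substantially either. This remains true if one forgets about fingerprints and only counts containers. All logarithms in this paper are natural.

\begin{thm}\label{thm:lower}
Let $s\ge2$, $K>s$, and $0<\kappa<K\log\frac{K}{K-1}$. There are arbitrarily small $q>0$ for which there exist $s$-uniform hypergraphs $\HH$ satisfying~\eqref{eq:deg}, with $n$ arbitrarily large, that have the following property. If $\cC$ is a family of sets of size at most $(1-1/K)n$ and each independent set of $\HH$ lies in a member of $\cC$, then
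\[
|\cC|\ge\exp\bigl(\kappa\cdot q\log(1/q)\cdot n\bigr).
\]
\end{thm}

For fixed $c>0$ and $q\to0$, at most $\exp\bigl((c+o(1))q\log(1/q)n\bigr)$ subsets of $V$ have size at most $cqn$. Hence, for all $s\ge2$ and $K>s$, the best coefficient of $qn$ in Theorem~\ref{thm:simple} lies between
\[
K\log\frac{K}{K-1}>1+\frac1{2K}\qquad\text{and}\qquad 30.
\]
It is never equal to $1$, and it tends to $1$ as $K/s\to\infty$. We do not determine its exact value when $K=O(s)$.

\subsection{Packaged statement}

Iterating Theorem~\ref{thm:simple} in the usual way gives containers that span few edges.

\begin{cor}\label{cor:packaged}
Under the hypothesis of Theorem~\ref{thm:simple}, for every $\eps\in(0,1)$ there is a container scheme whose fingerprints have size at most $(K/\eps)(30qn+2s)$ and whose containers span fewer than $\eps e(\HH)$ edges.
\end{cor}

\subsection{Organisation of the paper}

Section~\ref{sec:tech} states a general theorem about covers and deduces all our upper bounds from it. Section~\ref{sec:down} contains two lemmas on down-sets, which are used in Section~\ref{sec:proof} to prove the general theorem. Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}. The only outside tools are Harris's inequality~\cite{Har} and the standard tail bounds of Cantelli and Chernoff.

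\section{The main technical result}\label{sec:tech}

\subsection{A word of motivation}

The algorithms of~\cite{BMS,BS,ST} lower the uniformity by one in each round. The argument of Park and Pham halves it in each round. In both cases every round has a cost. Our argument does not reduce the uniformity at all.

Suppose that we want to count the minimal non-members $E$ of a down-set $\JJ$. Suppose also that adding any small member of $\JJ$ to a random member rarely takes it out of $\JJ$. This applies to each of the sets $E\setminus\{u\}$. So, if we add $E$ to a random member of $\JJ$, then most vertices of $E$ are \emph{pivotal}: deleting any one of them brings the set back into $\JJ$. Every other non-member inside the same set contains all the pivotal vertices, and thus nearly coincides with $E$. A second-moment calculation therefore involves only very large overlaps, and these can be controlled with almost no loss.

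The assumption on $\JJ$ can be arranged by fixing a few small sets, each of which lowers the probability of $\JJ$ by a constant factor. If we aim to exclude $\delta n$ vertices, then about $\delta qn$ such sets suffice, and they contain about $\delta s\cdot qn$ vertices in total. In Theorem~\ref{thm:simple} we have $\delta s=s/K\le1$, which is why the uniformity disappears.

Several ingredients come from earlier work. Campos and Samotij~\cite{CS} introduced the use of conditioned random sets, queries about sets of vertices, the probability of independence as a potential, and weighted covers in container lemmas. Bounding the weight of a cover by the expected number of vertices that cannot be added to a random independent set is the strategy of Campos and Cheng~\cite{CC}, and Ortega~\cite{Ort} formulated it for arbitrary down-sets. Comparing a planted edge with the other edges inside the same random set is central to~\cite{ALWZ,FKNP,PP}. Our assumption on $\JJ$ resembles the closure conditions used for monotone circuits~\cite{AB,Ros}. The new step is the pivot estimate, Lemma~\ref{lem:pivot}.

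\subsection{Covers and their weights}

A \emph{cover} of $\HH$ is a family $\GG$ of nonempty subsets of $V$ such that every edge of $\HH$ contains a member of $\GG$. We define its \emph{weight} by
\[
w_q(\GG)=\sum_{E\in\GG}|E|\,q^{|E|-1}.
\]
This is the derivative of the weight $\sum_E q^{|E|}$ used in~\cite{CS,PP}. Each singleton has weight one.

\subsection{The main technical result}

\begin{thm}\label{thm:main}
For every $\eps>0$ there is a constant $C_\eps$ for which the following holds. Let $\HH$ be a hypergraph on $n$ vertices whose edges are nonempty and have at most $s$ vertices, where $s\ge1$. Let $q\in(0,1)$ and $\delta\in(0,1]$, and let $b$ be either of the numbers
\begin{equation}\label{eq:b}
(5+25\delta s)\,qn+2s\qquad\text{and}\qquad(1+\eps)\,qn+C_\eps s\,(\delta qn+1).
\end{equation}
Then $\HH$ has a container scheme in which every fingerprint $S$ has at most $b$ elements and satisfies at least one of the following:
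\begin{itemize}
\item[(1)] $|f(S)|\le(1-\delta)n$;
\item[(2)] $\HH$ has a cover $\GG$ with $w_q(\GG)<\delta n$ such that every $I$ with $g(I)=S$ is independent in $\GG$.
\end{itemize}
In particular, if every cover of $\HH$ has weight at least $\delta n$, then all containers have at most $(1-\delta)n$ vertices.
\end{thm}

We shall only need the range $\delta s\le1$. We make no claim of optimality when $\delta s$ is large. For constant $\delta$ our bound is linear in $s$, as in~\cite[Appendix~A]{CC}, and the main theorem of~\cite{CC} gives smaller fingerprints when $s$ is large.

\subsection{The simple, packaged, and $\ell^2$ versions}

\begin{proof}[Derivation of Theorem~\ref{thm:simple}]
By~\eqref{eq:deg}, every cover $\GG$ satisfies
\[
e(\HH)\le\sum_{E\in\GG}\deg_\HH E\le\frac{Ke(\HH)}{n}\cdot w_q(\GG),
\]
so $w_q(\GG)\ge n/K$. Since $\Delta_1(\HH)\ge se(\HH)/n$, we have $K\ge s$. Apply Theorem~\ref{thm:main} with $\delta=1/K$. The first number in~\eqref{eq:b} is at most $30qn+2s$. The second, with $\eps/2$ in place of $\eps$, is at most $(1+\eps)qn$ once $K$ and $qn$ are both at least $4C_{\eps/2}s/\eps$.
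\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:packaged}]
If $C\subseteq V$ spans at least $\eps e(\HH)$ edges, then $\HH[C]$ satisfies~\eqref{eq:deg} with $K|C|/(\eps n)$ in place of $K$. For each such $C$, fix maps $f_C$ and $g_C$ given by Theorem~\ref{thm:simple}. Their containers omit at least $\eps n/K$ vertices of $C$.

Given $I\in\II(\HH)$, put $C_0=V$ and $C_{i+1}=f_{C_i}(g_{C_i}(I))$ for as long as $C_i$ spans at least $\eps e(\HH)$ edges. There are at most $K/\eps$ steps. Let $g(I)$ be the union of the fingerprints used. If $g(I)\subseteq I'$ and $g(I')\subseteq I$, then property~(b) and induction on $i$ show that $I$ and $I'$ produce the same fingerprints and the same sets $C_i$. Thus $g$ has property~(b), and the last set $C_i$ depends only on $g(I)$. We take this set as the container.
\end{proof}

Following~\cite{BS}, let $\sigma^{(t)}_\HH$ be the vector with coordinates $\deg_\HH T/\bigl(\binom st e(\HH)\bigr)$, indexed by the $t$-element sets $T$, and let $\|\cdot\|$ be the Euclidean norm.

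\begin{thm}\label{thm:l2}
Let $\HH$ be a nonempty $s$-uniform hypergraph with $n$ vertices, and let $q\in(0,1)$ and $\delta>0$ satisfy
\begin{equation}\label{eq:l2}
\sum_{t=1}^s\binom st^2\frac{\|\sigma_\HH^{(t)}\|^2}{t\,q^{t-1}}\le\frac1{\delta n}.
\end{equation}
Then $\HH$ has a container scheme with fingerprints of size at most $30qn+2s$ and containers of size at most $(1-\delta)n$.
\end{thm}

\begin{proof}
Since $\|\sigma^{(1)}_\HH\|^2\ge1/n$, the term $t=1$ shows that $\delta\le1/s^2$. Put $d(T)=\deg_\HH T/e(\HH)$. For every cover $\GG$, the Cauchy--Schwarz inequality gives
\[
1\le\Bigl(\sum_{E\in\GG}d(E)\Bigr)^2\le w_q(\GG)\sum_{T\neq\emptyset}\frac{d(T)^2}{|T|q^{|T|-1}}\le\frac{w_q(\GG)}{\delta n}.
\]
Now apply Theorem~\ref{thm:main}.
\end{proof}

For comparison, \cite[Theorem~2.1]{BS} assumes that
\[
300s^4\sum_{t=1}^s\binom{s-1}{t-1}\Bigl(\frac{5000s^3}{p}\Bigr)^{t-1}\|\sigma^{(t)}_\HH\|^2\le\frac1{\delta_0n}\le\frac p{500}
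\]
and excludes $\delta_0n$ vertices using fingerprints of size $30s^2pn$. As $\binom st^2\le s^{t+1}\binom{s-1}{t-1}$, this assumption implies~\eqref{eq:l2} with $q=p/(5000s^2)$ and $\delta=300s^2\delta_0$. It also implies $pn\ge150000s^4$. Theorem~\ref{thm:l2} therefore excludes $300s^2\delta_0n$ vertices using fingerprints of size at most $pn/(100s^2)$.

\section{Properties of down-sets}\label{sec:down}

\subsection{Links and blocked vertices}

A \emph{down-set} is a family $\JJ\subseteq2^V$ closed under taking subsets. For $S\in\JJ$, define the \emph{link} of $S$ and the set of vertices \emph{blocked} by $S$ as
\[
\JJ_S=\{A\subseteq V:S\cup A\in\JJ\}\qquad\text{and}\qquad N_\JJ(S)=\{v\in V:S\cup\{v\}\notin\JJ\}.
\]
The link is a nonempty down-set on the same ground set $V$, and it is contained in $\JJ$. For $A\in\JJ_S$ we have
\[
N_{\JJ_S}(A)=N_\JJ(S\cup A)\supseteq N_\JJ(S).
\]
We write $\MM_s(\JJ)$ for the family of minimal non-members of $\JJ$ that have at most $s$ elements. Larger minimal non-members are allowed to exist.

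Fix $p\in(0,1)$ and let $V_p$ contain each vertex independently with probability $p$. Put
\[
Z_\JJ(S)=\Pr(S\cup V_p\in\JJ),
\]
so that $Z_{\JJ_S}(A)=Z_\JJ(S\cup A)$. If few vertices are ever blocked, this probability cannot be too small.

\begin{lemma}\label{lem:Z}
Let $\JJ$ be a down-set and let $S\in\JJ$. If $|N_\JJ(S\cup A)|\le m$ for all $A\in\JJ_S$ with $|A|\le y$, then
\[
Z_\JJ(S)\ge(1-p)^m\Pr(|V_p|\le y).
\]
\end{lemma}

\begin{proof}
Build a random set $W\in\JJ_S$ as follows. Start with $W=\emptyset$ and examine the vertices in a fixed order. Skip $v$ if it is blocked by the current set $S\cup W$. Otherwise, add $v$ to $W$ if and only if $v\in V_p$.

For each $A\in\JJ_S$, exactly one sequence of decisions ends with $W=A$. The vertices skipped along the way lie in $N_\JJ(S\cup A)$. If $|A|\le y$, there are at most $m$ of them, so
\[
\Pr(W=A)\le p^{|A|}(1-p)^{n-|A|-m}=(1-p)^{-m}\Pr(V_p=A).
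\]
Summing over these $A$ gives $\Pr(|W|\le y)\le(1-p)^{-m}Z_\JJ(S)$. The lemma follows because $W\subseteq V_p$.
\end{proof}

\subsection{Stable links}

Let $\theta\in(0,1)$. We call a nonempty down-set $\JJ$ \emph{$(p,\theta,s)$-stable} if
\[
Z_\JJ(T)\ge\theta Z_\JJ(\emptyset)\qquad\text{for all }T\in\JJ\text{ with }|T|\le s-1.
\]

\begin{lemma}\label{lem:stable}
Suppose that $\Pr(|V_p|\le y)\ge\theta$ and that $k$ is a positive integer with $\theta^{k-1}\le(1-p)^m$. Let $\JJ$ be a nonempty down-set in which every member of size at most $y+k(s-1)$ blocks at most $m$ vertices. Then there is an $S\in\JJ$ with $|S|\le(k-1)(s-1)$ whose link is $(p,\theta,s)$-stable.
\end{lemma}

\begin{proof}
Put $S_0=\emptyset$. If the link of $S_i$ is not stable, choose $T\in\JJ_{S_i}$ with $|T|\le s-1$ and $Z_\JJ(S_i\cup T)<\theta Z_\JJ(S_i)$, and put $S_{i+1}=S_i\cup T$. If $S_k$ were defined, we would have $|S_k|\le k(s-1)$ and
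\[
Z_\JJ(S_k)<\theta^k\le\theta(1-p)^m.
\]
This contradicts Lemma~\ref{lem:Z}. So one of $S_0,\dots,S_{k-1}$ has a stable link.
\end{proof}

\section{Proof}\label{sec:proof}

\subsection{Outline}

We show that every nonempty down-set has one small member that can serve as a fingerprint. We assign this fingerprint to all members that contain it, remove them, and repeat with the remaining down-set. To find the member, we may assume that no small member blocks $\delta n$ vertices. Lemma~\ref{lem:stable} then supplies a stable link, and the pivot lemma shows that the small minimal non-members of this link have weight less than $\delta n$.

\subsection{The key lemma}

\begin{lemma}\label{lem:key}
Let $s$, $q$, $\delta$, and $b$ be as in Theorem~\ref{thm:main}, with $C_\eps$ sufficiently large. Every nonempty down-set $\JJ$ on an $n$-element set has a member $S$ with $|S|\le b$ such that
\[
|N_\JJ(S)|\ge\delta n\qquad\text{or}\qquad w_q\bigl(\MM_s(\JJ_S)\bigr)<\delta n.
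\]
\end{lemma}

\subsection{Derivation of Theorem~\ref{thm:main}}

Put $\JJ^1=\II(\HH)$. While the down-set $\JJ^i$ is nonempty, let $S_i\in\JJ^i$ be given by Lemma~\ref{lem:key}, and define
\[
f(S_i)=V\setminus N_{\JJ^i}(S_i)\qquad\text{and}\qquad\JJ^{i+1}=\{J\in\JJ^i:S_i\not\subseteq J\}.
\]
The family $\JJ^{i+1}$ is a down-set that does not contain $S_i$. Hence the sets $S_i$ are distinct and the process ends with the empty family. Let $\cS$ consist of all the $S_i$. For $I\in\II(\HH)$, let $g(I)=S_i$, where $i$ is the least index with $S_i\subseteq I$. Such an index exists because $I$ is eventually removed.

If $g(I)=S_i$, then $S_i\subseteq I\in\JJ^i$. No vertex of $I$ is then blocked by $S_i$ in $\JJ^i$, which gives property~(a). If $g(I)=S_i\subseteq I'$ and $g(I')=S_j\subseteq I$, then $j\le i$ and $i\le j$, which gives property~(b).

If $S_i$ satisfies the first alternative of Lemma~\ref{lem:key}, then (1) holds. Otherwise, let $\GG=\MM_s(\JJ^i_{S_i})$, so that $w_q(\GG)<\delta n$. The link $\JJ^i_{S_i}$ contains the empty set and no edge of $\HH$. As edges have at most $s$ vertices, $\GG$ is a cover of $\HH$. Every $I$ with $g(I)=S_i$ belongs to this link and is therefore independent in $\GG$. Thus (2) holds.\qed

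\subsection{The pivot lemma}

\begin{lemma}\label{lem:pivot}
Let $\theta\in[9/10,1)$ and $\eta=(1-\theta)/\theta^2$. Suppose that $p,q\in(0,1)$ and $y$ satisfy
\begin{equation}\label{eq:par}
\frac qp\le\theta^2\eta^\eta-\eta\qquad\text{and}\qquad\Pr(|V_p|\le y)\ge\theta.
\end{equation}
Let $\JJ$ be a $(p,\theta,s)$-stable down-set, and let $Y$ be distributed as $V_p$ conditioned on belonging to
\[
\JJ^*=\{J\in\JJ:|J|\le y+s-1\}.
\]
Then $w_q(\MM_s(\JJ))\le\Ex|N_\JJ(Y)|$.
\end{lemma}

\begin{proof}
Write $\MM=\MM_s(\JJ)$, $Z=Z_\JJ$, and $\rho=q/p$, and note that $0<\eta<1$. We may assume that $\MM$ is nonempty. For nonempty $T\subseteq V$, define
\[
h(T)=\sum_{E\in\MM:\,E\supseteq T}q^{|E\setminus T|},
\]
and let $h^*>0$ be the largest of these numbers. Our main task is to prove that
\begin{equation}\label{eq:self}
h(T)\le h^*\cdot\Pr(Y\cup T\notin\JJ)\qquad\text{for all nonempty }T\in\JJ.
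\end{equation}

Let us first see why this suffices. Since $Y=\emptyset$ with positive probability, \eqref{eq:self} shows that $h(T)<h^*$ for $T\in\JJ$. If $T\notin\JJ$, then $h(T)=1$ when $T\in\MM$, and $h(T)=0$ otherwise. Hence $h^*=1$. It follows that $h(\{v\})\le\Pr(v\in N_\JJ(Y))$ for every vertex $v$, whether or not $\{v\}\in\JJ$. Since $\sum_vh(\{v\})=w_q(\MM)$, summing over $v$ proves the lemma.

Now fix a nonempty $T\in\JJ$ and let
\[
X=\sum_{E\in\MM:\,E\supseteq T}\rho^{|E\setminus T|}\,\one[E\setminus T\subseteq Y].
\]
If $X>0$, then $Y\cup T\notin\JJ$. Writing $1=X/X$ on this event and expanding the numerator, as in Aldous's harmonic mean formula~\cite{Ald}, we obtain
\begin{equation}\label{eq:harm}
\Pr(Y\cup T\notin\JJ)\ge\sum_{E\in\MM:\,E\supseteq T}\rho^{|E\setminus T|}\,\Pr(E\setminus T\subseteq Y)\;\Ex\bigl[X^{-1}\bigm|E\setminus T\subseteq Y\bigr].
\end{equation}
Fix $E\in\MM$ with $E\supseteq T$ and put $A=E\setminus T$. The set $A$ is nonempty because $T\in\JJ$. It is a proper subset of $E$ because $T\neq\emptyset$. In particular, $A\in\JJ$ and $|A|\le s-1$. We estimate the term of~\eqref{eq:harm} indexed by $E$ in three steps.

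\medskip\noindent\textbf{Step 1: planting $A$.}
The events $A\cup V_p\in\JJ$ and $|V_p|\le y$ are decreasing, and together they imply $A\cup V_p\in\JJ^*$. By Harris's inequality and stability,
\begin{equation}\label{eq:plant}
\Pr(A\cup V_p\in\JJ^*)\ge\theta Z(A)\ge\theta^2Z(\emptyset).
\end{equation}
As $\Pr(V_p\in\JJ^*)\le Z(\emptyset)$, this gives
\begin{equation}\label{eq:first}
\Pr(A\subseteq Y)=\frac{p^{|A|}\Pr(A\cup V_p\in\JJ^*)}{\Pr(V_p\in\JJ^*)}\ge\theta^2p^{|A|}.
\end{equation}
Write $\Pr\nolimits_A$ and $\Ex_A$ for probability and expectation given $A\subseteq Y$. Under this conditioning, $Y$ is distributed as $A\cup V_p$ given the decreasing event $A\cup V_p\in\JJ^*$. A second application of Harris's inequality yields
\begin{equation}\label{eq:dom}
\Pr\nolimits_A(B\subseteq Y)\le p^{|B|}\qquad\text{for all }B\subseteq V\setminus A.
\end{equation}

\medskip\noindent\textbf{Step 2: most vertices of $A$ are pivotal.}
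Let
\[
U=\{u\in A:(Y\cup T)\setminus\{u\}\notin\JJ\}
\]
be the set of vertices of $A$ that are not pivotal. Suppose that $Y=A\cup V_p\in\JJ^*$ and $u\in U$. Then $V_p\in\JJ$ but $V_p\cup(E\setminus\{u\})\notin\JJ$. By the minimality of $E$, the set $E\setminus\{u\}$ is a member of $\JJ$, and it has at most $s-1$ elements. Stability and~\eqref{eq:plant} now give
\[
\Pr\nolimits_A(u\in U)\le\frac{Z(\emptyset)-Z(E\setminus\{u\})}{\Pr(A\cup V_p\in\JJ^*)}\le\frac{1-\theta}{\theta^2}=\eta
\]
for each $u\in A$. Therefore
\begin{equation}\label{eq:U}
\Ex_A|U|\le\eta|A|.
\end{equation}

\medskip\noindent\textbf{Step 3: only large overlaps contribute.}
Suppose that $E'\in\MM$ contributes to $X$, that is, $T\subseteq E'\subseteq Y\cup T$. If $u\in E\setminus E'$, then $u\in A$ and $(Y\cup T)\setminus\{u\}$ still contains $E'$, so $u\in U$. Thus $|E\setminus E'|\le|U|$, and consequently
\begin{equation}\label{eq:XX}
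X\le\eta^{-|U|}X',\qquad\text{where}\qquad X'=\sum_{E'\in\MM:\,E'\supseteq T}\eta^{|E\setminus E'|}\rho^{|E'\setminus T|}\,\one[E'\setminus T\subseteq Y].
\end{equation}
Group the terms of $X'$ according to the set $L=E\setminus E'\subseteq A$, and note that $|E'\setminus T|=|A|-|L|+|E'\setminus E|$. By~\eqref{eq:dom} and $\rho p=q$,
\[
\Ex_AX'\le\sum_{L\subseteq A}\eta^{|L|}\rho^{|A|-|L|}\sum_{E'\in\MM:\,E\setminus E'=L}q^{|E'\setminus E|}.
\]
The inner sum is at most $h(E\setminus L)$, which is at most $h^*$ because $E\setminus L\supseteq T$ is nonempty. Hence $\Ex_AX'\le(\eta+\rho)^{|A|}h^*$. Using Jensen's inequality twice, together with~\eqref{eq:U}, \eqref{eq:XX}, and~\eqref{eq:par}, we get
\[
\Ex_A[X^{-1}]\ge\exp(-\Ex_A\log X)\ge\frac{\eta^{\Ex_A|U|}}{\Ex_AX'}\ge\frac1{h^*}\Bigl(\frac{\eta^\eta}{\eta+\rho}\Bigr)^{|A|}\ge\frac1{\theta^{2|A|}h^*}\ge\frac1{\theta^2h^*}.
\]

\medskip
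By this and~\eqref{eq:first}, the term of~\eqref{eq:harm} indexed by $E$ is at least $(\rho p)^{|A|}/h^*=q^{|E\setminus T|}/h^*$. Summing over $E$ gives~\eqref{eq:self}.
\end{proof}

\subsection{Proof of the key lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
If $b\ge n$, let $S$ be a maximal member of $\JJ$. Then $\MM_s(\JJ_S)$ consists of the singletons outside $S$, so its weight equals $|N_\JJ(S)|$ and one of the two alternatives holds. Assume from now on that $b<n$.

We shall choose $\theta\in[9/10,1)$ and $p\in(0,1)$ satisfying the first inequality in~\eqref{eq:par}, and then set
\[
y=pn+\sqrt{\frac{\theta pn}{1-\theta}}\qquad\text{and}\qquad k=\Bigl\lceil\delta n\cdot\frac{\log(1-p)}{\log\theta}\Bigr\rceil+1.
\]
The variance of $|V_p|$ is at most $pn$, so Cantelli's inequality gives $\Pr(|V_p|\le y)\ge\theta$. Also $\theta^{k-1}\le(1-p)^{\delta n}$. We need the choice to ensure that
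\begin{equation}\label{eq:budget}
y+k(s-1)\le b.
\end{equation}

For the first value of $b$ in~\eqref{eq:b}, take $\theta=9/10$ and $p=2q$. Then $\eta=10/81$ and $\theta^2\eta^\eta-\eta=0.502\ldots>q/p$. Since $b<n$, we have $p<2/5$, and so $-\log(1-p)\le1.3p$. Therefore $k\le25\delta qn+2$. Moreover, $y=2qn+3\sqrt{2qn}\le5qn+3/2$, and~\eqref{eq:budget} follows.

For the second value, take $p=(1+\eps/2)q$. As $\theta^2\eta^\eta-\eta\to1$ when $\theta\to1$, some $\theta$ depending only on $\eps$ satisfies the first inequality in~\eqref{eq:par}. Since $b<n$, we have $p<(1+\eps/2)/(1+\eps)$, and so $-\log(1-p)=O_\eps(q)$. Thus $k=O_\eps(\delta qn+1)$. The AM--GM inequality gives $y\le(1+\eps)qn+O_\eps(1)$, so~\eqref{eq:budget} holds when $C_\eps$ is large enough.

Suppose now that every member of $\JJ$ of size at most $b$ blocks fewer than $\delta n$ vertices, as otherwise we are done. Lemma~\ref{lem:stable}, with $m=\delta n$, gives an $S\in\JJ$ with $|S|\le(k-1)(s-1)$ whose link is $(p,\theta,s)$-stable. Apply Lemma~\ref{lem:pivot} to $\JJ_S$. The random set $Y$ in that lemma always satisfies $S\cup Y\in\JJ$ and $|S\cup Y|\le y+k(s-1)\le b$. Hence
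\[
w_q\bigl(\MM_s(\JJ_S)\bigr)\le\Ex|N_\JJ(S\cup Y)|<\delta n.\qedhere
\]
\end{proof}

\section{Lower bounds on the number of containers}\label{sec:lower}

\subsection{Outline}

We first show that, in a dense random graph, no set of vertices contains much more than its fair share of the independent sets of a suitable size. The upper bound in this count uses the maximum-degree ordering of Kleitman and Winston~\cite{KW}. We then take many disjoint copies of the graph and pad each edge with $s-2$ further vertices.

\subsection{A graph with evenly spread independent sets}

\begin{lemma}\label{lem:graph}
Fix $\gamma\in(0,1/2)$, let $D$ be a sufficiently large integer, and put
\[
\ell=\Bigl\lfloor\frac{(1-\gamma)\log D}{-\log(1-\gamma)}\Bigr\rfloor.
\]
There is a graph $F$ on $D$ vertices with all degrees between $(1-\gamma)\gamma D$ and $(1+\gamma)\gamma D$ that has independent $\ell$-sets, and in which every vertex set $A$ contains at most a proportion $(|A|/D+\gamma)^\ell$ of them.
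\end{lemma}

\begin{proof}
Let $F$ be the random graph $G(D,\gamma)$. Put $\xi=(\log D)^{-2}$, $R=(\log D)^6$, and $\beta=(1+\xi)(1-\gamma)<1$. Note that $\ell=O(\log D)$ and $(1-\gamma)^\ell D\ge D^\gamma$. With probability tending to one, the degree condition holds and so do the following:
\begin{itemize}
\item[(i)] every set of $i<\ell$ vertices has at least $(1-\xi)(1-\gamma)^iD$ common non-neighbours outside it;
\item[(ii)] every set of $j\ge R$ vertices spans at most $\beta\binom j2$ non-edges.
\end{itemize}
Indeed, by Chernoff's bound, a given set violates (i) with probability $\exp(-\Omega(\xi^2D^\gamma))$, and there are $\exp(O(\log^2D))$ sets to consider. A given $j$-set violates (ii) with probability $\exp(-\Omega(\xi^2j^2))\le\exp(-\Omega(j\log^2D))$, and there are at most $D^j$ such sets. Fix a graph $F$ with these properties.

Choosing vertices one at a time and using (i), we see that $F$ has at least
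\begin{equation}\label{eq:many}
\bigl((1-\xi)D\bigr)^\ell(1-\gamma)^{\binom\ell2}/\ell!
\end{equation}
independent $\ell$-sets.

Put $a_i=2iR\beta^{-i}$. We claim that every set $A$ contains at most
\begin{equation}\label{eq:few}
(|A|+a_i)^i\beta^{\binom i2}/i!
\end{equation}
independent $i$-sets. This is clear for $i=1$, so let $i\ge2$ and use induction. By (ii), every nonempty set of $j$ vertices contains a vertex with at most $\beta j+R$ non-neighbours in that set. Removing such vertices one by one, we list $A$ as $v_{|A|},\dots,v_1$, where $v_j$ has at most $\beta j+R$ non-neighbours among $v_1,\dots,v_{j-1}$. Classify the independent $i$-sets in $A$ by their vertex of largest index. Since $(R+a_{i-1})/\beta\le a_i-1$, their number is at most
\[
\sum_{j=1}^{|A|}\frac{(\beta j+R+a_{i-1})^{i-1}\beta^{\binom{i-1}2}}{(i-1)!}
\le\frac{\beta^{\binom i2}}{(i-1)!}\sum_{j=1}^{|A|}(j-1+a_i)^{i-1}
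\le\frac{\beta^{\binom i2}}{(i-1)!}\int_0^{|A|}(x+a_i)^{i-1}\,dx.
\]
This proves the claim.

Finally, $a_\ell\le2\ell RD^{1-\gamma}=o(D)$ and $(1+\xi)^\ell=1+o(1)$. The ratio of~\eqref{eq:few}, with $i=\ell$, to~\eqref{eq:many} is therefore
\[
\Bigl(\frac{|A|+a_\ell}{(1-\xi)D}\cdot(1+\xi)^{(\ell-1)/2}\Bigr)^\ell\le\Bigl(\frac{|A|}D+\gamma\Bigr)^\ell.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Since $K>s$ and $\kappa<K\log\frac K{K-1}$, we may choose $\gamma\in(0,1/K)$ so small that
\begin{equation}\label{eq:gamma}
2\cdot\frac{1+\gamma}{1-\gamma}+s-2\le K\qquad\text{and}\qquad\frac{(1-\gamma)^2\gamma}{-\log(1-\gamma)}\cdot K\log\frac1{1-1/K+\gamma}>\kappa.
\end{equation}
Let $D$ be large, let $F$ and $\ell$ be given by Lemma~\ref{lem:graph}, and let $d$ be the average degree of $F$. Put $q=1/(Kd)$, which tends to zero as $D\to\infty$. Take $M$ disjoint copies of $F$, where $M$ is large in terms of all the other parameters, and put $n=MD$. An edge of $\HH$ consists of an edge of one copy of $F$ together with one vertex from each of $s-2$ other copies.

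To verify~\eqref{eq:deg}, consider a uniformly random edge $E$ of $\HH$. A vertex $v$ belongs to $E$ with probability $(2\deg_Fv/d+s-2)/n$, which is at most $K/n$ by~\eqref{eq:gamma}. A pair of vertices in the same copy lies in $E$ with probability at most $2/(nd)=2Kq/n$. No three vertices of one copy lie in $E$. A set that meets at least two copies lies in $E$ with probability at most $(s/M)^2$, which is less than $Kq^{s-1}/n$ for large $M$. Thus~\eqref{eq:deg} holds.

Choose a uniformly random independent $\ell$-set in each copy of $F$, independently. Their union $I$ is independent in $\HH$. Suppose that $|C|\le(1-1/K)n$ and that $C$ contains $c_iD$ vertices of the $i$th copy. By Lemma~\ref{lem:graph} and the AM--GM inequality,
\[
\Pr(I\subseteq C)\le\prod_{i=1}^M(c_i+\gamma)^\ell\le(1-1/K+\gamma)^{\ell M}.
\]
Every family $\cC$ as in the theorem therefore satisfies
\[
\log|\cC|\ge\ell M\log\frac1{1-1/K+\gamma}.
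\]
On the other hand,
\[
q\log(1/q)\,n\le\frac{M\log(KD)}{K(1-\gamma)\gamma}.
\]
As $D\to\infty$, the ratio of these two right-hand sides tends to the left-hand side of the second inequality in~\eqref{eq:gamma}. It therefore exceeds $\kappa$ for all large $D$.\qed

\end{document}
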